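# The Ozsváth–Szabó and Seiberg–Witten invariants agree modulo 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zemke expressed certain sums of Ozsváth–Szabó invariants of a 4-manifold with a non-separating hypersurface as Lefschetz numbers on reduced Floer homology. We show that every individual mod 2 invariant of every closed 4-manifold with $b^+\ge2$ is the rank of an operator on the reduced Floer homology of a 3-manifold. The operator is part of the module structure, and the same formula holds in monopole Floer homology. It follows that the Ozsváth–Szabó and Seiberg–Witten invariants agree modulo 2.

## 1. Introduction

Manifolds are smooth, compact, connected and oriented. Floer groups and 4-manifold invariants have coefficients in $\mathbb F=\mathbb Z/2$. Put $\mathbb A(X)=\mathbb F[U]\otimes\Lambda^*(H_1(X)/\mathrm{Tors})$. For a closed 4-manifold $X$ with $b^+(X)\geq 2$ and $\mathfrak t\in\mathrm{Spin}^c(X)$, let
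$$\Phi_{X,\mathfrak t},\ SW_{X,\mathfrak t}:\mathbb A(X)\to\mathbb F$$
be the Ozsváth–Szabó mixed invariant and the Seiberg–Witten invariant. Both are supported in degree $d(\mathfrak t)=(c_1(\mathfrak t)^2-2\chi-3\sigma)/4$, and both vanish for all but finitely many $\mathfrak t$.

### Previous results

Suppose $W$ is obtained by cutting $X$ along a non-separating hypersurface $Y$, and $\mathfrak s\in\mathrm{Spin}^c(W)$ has the same restriction to both ends. If $\mathfrak s|_Y$ is non-torsion or $b^+(W)>0$, Zemke [Z1, Theorem 1.1] proved that for $\xi\in\mathbb A(W)$,
$$\mathrm{Lef}\big(F_{W,\mathfrak s}(\xi\otimes-)\text{ on }HF_{\rm red}(Y,\mathfrak s|_Y)\big)=\sum_{\mathfrak t|_W=\mathfrak s}\Phi_{X,\mathfrak t}(\xi).\tag{1}$$
He also proved a version with Novikov coefficients. For rational homology spheres $Y$, there are monopole analogues due to Frøyshov [Fr] and Lin–Ruberman–Saveliev [LRS].

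Zemke points out that (1) could also be approached through the conjectured equivalence of the two four-dimensional theories, and in particular the conjecture $\Phi=SW$. That equality has been checked in cases where both sides can be computed, for example in [OS4, JM, Z1].

In dimension three, the Floer groups were identified by Kutluhan–Lee–Taubes [KLT], and by Colin–Ghiggini–Honda [CGH] using work of Taubes. Lee [Le] outlines an analytic approach to comparing cobordism maps, but I know of no completed comparison. Papers from 2026 still treat the four-dimensional equivalence as open [Br, Ii].

### New results

**Theorem 1.** For every closed 4-manifold $X$ with $b^+(X)\ge2$ and every $\mathfrak t\in\mathrm{Spin}^c(X)$,
$$\Phi_{X,\mathfrak t}=SW_{X,\mathfrak t}:\mathbb A(X)\to\mathbb F.$$

This follows from a three-dimensional formula. Unlike (1), it needs no non-separating hypersurface, isolates each $\mathrm{Spin}^c$ structure, and allows every insertion.

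**Theorem 2.** Let $X$ and $\mathfrak t$ be as above, and let $a\in\mathbb A(X)$ have degree $d(\mathfrak t)$. There are a closed 3-manifold $M$, a torsion $\mathfrak r\in\mathrm{Spin}^c(M)$, and $w\in\mathbb A(M)$ such that
$$\Phi_{X,\mathfrak t}(a)=\operatorname{rank}\big(w\text{ on }HF_{\rm red}(M,\mathfrak r)\big),\qquad SW_{X,\mathfrak t}(a)=\operatorname{rank}\big(w\text{ on }HM_{\rm red}(M,\mathfrak r)\big).$$
Each rank is $0$ or $1$.

Theorem 1 has the following immediate consequences.

* The Heegaard Floer Lefschetz number in (1) equals $\sum_{\mathfrak t|_W=\mathfrak s}SW_{X,\mathfrak t}(\xi)$. The Novikov version also holds with $SW$ in place of $\Phi$.
* Baldridge's formula for circle bundles [Ba] holds for $\Phi$. This extends Zemke's computation for $Y\times S^1$.
* The grid-diagram algorithm of [MOT] computes the mod 2 invariants $SW_{X,\mathfrak t}(U^k)$.

As in [Z1], the results are modulo 2. We do not claim that the three-dimensional isomorphisms commute with cobordism maps.

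### Idea of the proof

Tie many right-handed trefoils into the attaching circles of a 2-handlebody. Untying them gives a map into the Floer homology of its boundary. We show that only the relative invariants of the 2-handlebody survive in the images of all these maps. A variant using Bing doubles turns the map into the action of an element of $\Lambda^*H_1$, and the isomorphism of [KLT] respects this action.

## 2. Quoted results

Let $R=\mathbb F[[U]]$. Throughout, $H$ denotes either the completed group $\mathbf{HF}^-$ or $\widehat{HM}_\bullet$.

Both theories have properties (P1)–(P5) below. For Heegaard Floer homology see [OS1], [OS2, §§3, 7–9], [OS5, §4] and [MO, §2], with [Z2] for independence of basepoints and paths. For monopole Floer homology see [KM, §3, §§25–28, §39.3, §40] and [KMOS, §2].

**(P1) Modules.** The group $H(Y)=\bigoplus_{\mathfrak s}H(Y,\mathfrak s)$ is a finitely generated $R$-module with an action of $\mathbb A(Y)$, and $H(S^3)=R$. The summand $H(Y,\mathfrak s)$ vanishes if $c_1(\mathfrak s)$ is nonzero on an embedded sphere or torus. The reduced group $H_{\rm red}$ is the $R$-torsion submodule, and is finite.

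Write $H^t(Y)$ for the sum over torsion $\mathfrak s$. It is the completion of a $\mathbb Q$-graded module that is bounded above and finite in each degree.

**(P2) Cobordisms.** A $\mathrm{Spin}^c$ cobordism $(W,\mathfrak t):Y_0\to Y_1$ induces an $R$-linear map $F_{W,\mathfrak t}$ with the following properties.

* It intertwines the actions of classes in $H_1(Y_0)$ and $H_1(Y_1)$ that are homologous in $W$.
* Between torsion summands it is homogeneous. If $b_1(Y_0)=b_1(Y_1)$, its degree is $(c_1(\mathfrak t)^2-2\chi-3\sigma)/4$.
* If $b^+(W)>0$, its image lies in $H_{\rm red}(Y_1)$.
* For each $m$, all but finitely many $F_{W,\mathfrak t}$ have image in $U^mH(Y_1)$. Hence the total map $F_W=\sum_{\mathfrak t}F_{W,\mathfrak t}$ is defined. For a product it is the identity.
* If $W=W_2\circ W_1$, then $F_{W_2,\mathfrak t_2}F_{W_1,\mathfrak t_1}$ is the sum of the $F_{W,\mathfrak t}$ with $\mathfrak t|_{W_i}=\mathfrak t_i$.

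**(P3) Blow-up.** If $\mathfrak t'$ extends $\mathfrak t$ over $W\#\overline{\mathbb{CP}}{}^2$ and $\langle c_1(\mathfrak t'),E\rangle=\pm(2j+1)$, then its map is $U^{j(j+1)/2}F_{W,\mathfrak t}$.

**(P4) Exact triangle.** For a knot $K\subset Y$ with framing $\lambda$, let $W_\lambda:Y\to Y_\lambda$ be the surgery trace. Let $G_\lambda:Y_\lambda\to Y_{\lambda+1}$ and $V_\lambda:Y_\lambda\to Y$ attach a 2-handle along a meridian of $K$, with framing $-1$ and $0$ respectively. Their total maps form an exact triangle
$$H(Y)\xrightarrow{f_\lambda}H(Y_\lambda)\xrightarrow{g_\lambda}H(Y_{\lambda+1})\xrightarrow{v_{\lambda+1}}H(Y).$$

**(P5) Duality and gluing.** There is a perfect pairing $H_{\rm red}(N,\mathfrak s)\times H_{\rm red}(-N,\mathfrak s)\to\mathbb F$. Turning a cobordism around gives the adjoint map.

For $Z$ with connected boundary, put $\psi_{Z,\mathfrak t}=F_{Z\setminus B^4,\mathfrak t}(1)$. Suppose $X=Z_1\cup_NZ_2$, both $b^+(Z_i)$ are positive, and $H_2(N)\to H_2(X)$ is zero. Then $\mathfrak t$ is determined by its restrictions to the $Z_i$, and
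$$\mathfrak m_{X,\mathfrak t}(a_1a_2)=\langle a_1\psi_{Z_1,\mathfrak t},\,a_2\psi_{Z_2,\mathfrak t}\rangle\qquad(a_i\in\mathbb A(N)).$$
Here $\mathfrak m$ is $\Phi$ or $SW$, according to the theory.

We use only one comparison between the theories.

**(KLT)** For torsion $\mathfrak s$, the two versions of $H(Y,\mathfrak s)$ are isomorphic by an $R$-linear map commuting with $\mathbb A(Y)$ [KLT, I, Main Theorem; V, Theorem 1.4].

Parts I–IV of [KLT] are written over $\mathbb Z$. The isomorphism is built from chain-level equivalences compatible with the actions, and we use it with coefficients in $\mathbb F$. For torsion $\mathfrak s$, the balanced perturbation in [KLT] is exact.

We also use the large surgery and Künneth formulas, for Heegaard Floer homology only. They are stated in §5.

### Conventions

Finitely generated $R$-modules are compact in the $U$-adic topology, and their submodules are closed.

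An element of $H^t$ is *homogeneous* if it lies in one $\mathrm{Spin}^c$ summand and one degree. A submodule is homogeneous if it contains the homogeneous components of its elements.

Call a decomposition $W=W_2\circ W_1$ along $Y$ *clean* if $H_2(Y)\to H_2(W,\partial W)$ is zero. By Mayer–Vietoris, $\mathrm{Spin}^c$ structures are then determined by their restrictions, so $F_{W,\mathfrak t}=F_{W_2,\mathfrak t}F_{W_1,\mathfrak t}$.

A decomposition is clean if $W_2$, or $W_1$ turned around, consists of 2-handles attached along rationally null-homologous knots in $Y$. Indeed, every class in $H_2(Y)$ can then be represented away from these knots and pushed into $\partial W$.

## 3. Bing doubles and the homology action

Let $\gamma\subset N$ be a framed knot, and let $c\cup e$ be its Bing double in a tubular neighbourhood $\nu\gamma$. Inside $\nu\gamma$, each of $c$ and $e$ bounds a disc. Each also bounds a punctured torus disjoint from the other. The meridian of $\gamma$ bounds a surface in $\nu\gamma$ disjoint from both.

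Write $N(p,q)$ for surgery on $(c,e)$ with coefficients $(p,q)$. Then $N(\infty,\pm1)\cong N$ and $N(0,\infty)\cong N\#(S^1\times S^2)$. We call $N(0,1)$ the *positive modification* of $N$ along $\gamma$, and $N(0,-1)$ the *negative modification*. Reversing the orientation of $N$ interchanges the two.

For a framed link $\Gamma$ with a sign on each of its $k$ components, let $N^\Gamma$ be the result of all the modifications. Define two cobordisms:

* $D:N^\Gamma\to N$ attaches 2-handles along $0$-framed meridians $\mu_i$ of the $c_i$.
* $\bar D:N\to N^\Gamma$ attaches $0$-framed 2-handles along the $c_i$.

Put
$$\pi=F_D,\qquad\iota=F_{\bar D},\qquad z=\mu_1\cdots\mu_k\in\mathbb A(N^\Gamma).$$
The maps $\pi$ and $\iota$ can be computed one component at a time, in any order.

The punctured tori bounded by the $c_i$ close up to tori $T_i\subset N^\Gamma$ dual to the $\mu_i$. Each $\mathfrak s\in\mathrm{Spin}^c(N)$ extends uniquely over $D$ with $c_1$ zero on all $T_i$. Call its restriction to the other end $\mathfrak s^\Gamma$. It is torsion exactly when $\mathfrak s$ is.

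By (P1), $H(N^\Gamma)=\bigoplus_{\mathfrak s}H(N^\Gamma,\mathfrak s^\Gamma)$, and only these extensions contribute to $\pi$ and $\iota$.

**Lemma 3.1.** Suppose a cobordism $W:N_0\to N_1$ contains a product $\nu\Gamma\times[0,1]$. Modify this product to obtain $W^\Gamma:N_0^\Gamma\to N_1^\Gamma$. There is a bijection $\mathfrak t\mapsto\mathfrak t^\Gamma$ from $\mathrm{Spin}^c(W)$ to the structures on $W^\Gamma$ with $c_1$ zero on all $T_i$, and
$$F_{W,\mathfrak t}\,\pi=\pi\,F_{W^\Gamma,\mathfrak t^\Gamma}.$$

*Proof.* Let $C=W\circ D\cong D\circ W^\Gamma$. It arises from $W$ by attaching handles along the null-homologous curves $c_i$. So $\mathfrak t$ extends uniquely over $C$ with $c_1$ zero on the $T_i$.

It also arises from $W^\Gamma$ by attaching handles along the $\mu_i$. These form a basis of a free summand of $H_1(W^\Gamma)$, so $H^2(C)\cong H^2(W^\Gamma)$. This gives the bijection. By the composition law, both sides of the formula equal the map of $C$ in the extended structure. ∎

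**Lemma 3.2.** If all signs are positive, $\iota$ is split injective over $R$. If all signs are negative, $\pi$ is split surjective over $R$.

*Proof.* It suffices to treat one component. In the positive case, follow $\bar D$ by
$$N(0,1)\to N(0,\infty)\to N,$$
which consists of a 2-handle along a $0$-framed meridian of $e$, and then a 3-handle. Reordering the 2-handles turns the composite into
$$N(\infty,1)\to N(\infty,\infty)\to N(0,\infty)\to N.$$
The first step is a blow-up, and the other two cancel. So the composite is $(N\times I)\#\overline{\mathbb{CP}}{}^2$.

Classes from $H_2(N(0,1))$ have square zero, and hence no $E$-component. The original decomposition is therefore clean. Taking $\langle c_1,E\rangle=1$ in (P3) gives a left inverse for $\iota$ on each summand.

For a negative modification, apply this construction to $-N$ and turn the cobordisms around. This gives a right inverse for $\pi$. ∎

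Let $Y^\#=Y\#(S^1\times S^2)$, and let $\eta$ be its circle factor. Let $b_1,b_2:H^t(Y)\to H^t(Y^\#)$ be the total maps of a 1-handle and of a 2-handle along a $0$-framed unknot.

**Lemma 3.3.** We have $H^t(Y^\#)=\operatorname{im}b_1\oplus\operatorname{im}b_2$. Moreover, $\eta b_1=b_2\epsilon$ for an $R$-automorphism $\epsilon$ of $H^t(Y)$ that preserves the $\mathrm{Spin}^c$ summands. In particular, if $B$ is a 1-handlebody, then $\psi_B$ generates $H(\partial B)$ under the actions of $R$ and $\mathbb A(\partial B)$.

*Proof.* Let $g_0$ be the map following $b_2$ in the triangle for the unknot. Its handle cancels the 1-handle, so $g_0b_1$ is an isomorphism. Exactness gives the splitting. A cancelling 3-handle shows that $b_2$ is injective.

The curve $\eta$ bounds in the cobordisms defining $g_0$ and $b_2$. Hence $g_0\eta=0$ and $\eta b_2=0$, and so $\eta b_1=b_2\epsilon$ for some $\epsilon$.

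In Heegaard Floer homology, $\ker\eta=\operatorname{im}\eta$ on $H^t(Y^\#)$ by [OS1, Proposition 6.4]. By (KLT), this holds in both theories. Thus
$$\operatorname{im}b_2\subset\operatorname{im}\eta=\operatorname{im}(b_2\epsilon).$$
So $\epsilon$ is a surjective endomorphism of a Noetherian module, and is bijective. The last assertion follows by induction on the number of 1-handles. ∎

The next lemma is a form of the known relation between the $H_1$-action and surgery on loops; compare [DLVW].

**Lemma 3.4.** Let $a\in\mathbb A(N)$. Represent it using loops disjoint from $\nu\Gamma$, and let $\tilde a\in\mathbb A(N^\Gamma)$ be the resulting element. Then $\tilde a z=\iota\,a\,\pi\,\epsilon^k$ on $H^t(N^\Gamma)$.

*Proof.* Let $W$ be any cobordism starting at $Y$. Let $\mu$ be a framed interior loop that is homologous to a class, also written $\mu$, in the outgoing end.

A collar of $Y$, joined to a neighbourhood of $\mu$, is a 1-handle cobordism. Call its complement $C$. Surgery on $\mu$ replaces this 1-handle by a 2-handle along a $0$-framed unknot. If $W_\mu$ is the surgered cobordism, then on $H^t(Y)$,
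$$\mu F_W=F_C\,\eta\,b_1=F_C\,b_2\,\epsilon=F_{W_\mu}\epsilon.$$

The double $\bar D\circ D$ is $N^\Gamma\times I$ surgered along $\mu_1,\dots,\mu_k$. Applying the formula $k$ times gives $z=\iota\pi\epsilon^k$. Finally, $\tilde a\iota=\iota a$ by (P2). ∎

## 4. Changing the framing of a handle

Let $K\subset Y$ be rationally null-homologous. Label framings by their rational self-linking numbers $\lambda$, which form a coset of $\mathbb Z$. Write $f_{\lambda,\mathfrak u}$ and $v_{\lambda,\mathfrak v}$ for the $\mathrm{Spin}^c$ components of $f_\lambda$ and $v_\lambda$.

The group $H_2(Y)$ comes from the knot exterior, and so does $H_2(Y_\lambda)$ if $\lambda\ne0$. Hence a structure on $W_\lambda$ or $V_\lambda$ that is torsion on $Y_\lambda$ is torsion on $Y$. The converse holds if $\lambda\neq0$.

Cap off a fixed rational Seifert chain for $K$. This gives a class $S_\lambda$, of square $\lambda$ in $W_\lambda$ and $-\lambda$ in $V_\lambda$. Put $\kappa(\mathfrak u)=\langle c_1(\mathfrak u),S_\lambda\rangle$. The extensions of a given structure on $Y$ form a free $\mathbb Z$-orbit, with $\kappa(\mathfrak u+j)=\kappa(\mathfrak u)+2j$.

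A handle slide gives
$$\begin{aligned}G_\lambda\circ W_\lambda&\cong W_{\lambda+1}\#\overline{\mathbb{CP}}{}^2,& S_\lambda&=S_{\lambda+1}+E,\\ V_{\lambda+1}\circ G_\lambda&\cong V_\lambda\#\overline{\mathbb{CP}}{}^2,& S_{\lambda+1}&=S_\lambda+E.\end{aligned}\tag{2}$$
As in the proof of the exact triangle in [KMOS], we combine this with the composition and blow-up formulas:
$$g_\lambda f_{\lambda,\mathfrak u}=\sum_{j\in\mathbb Z}U^{j(j+1)/2}f_{\lambda+1,\mathfrak u^++j},\qquad v_{\lambda+1,\mathfrak v}\,g_\lambda=\sum_{j\in\mathbb Z}U^{j(j+1)/2}v_{\lambda,\mathfrak v^++j}.\tag{3}$$
The superscript $+$ denotes the bijection that preserves the restriction to $Y$ and raises $\kappa$ by $1$. The exponent of $U$ is zero exactly for $j=0,-1$.

Put $\mathcal F_\lambda=\sum_{\mathfrak u}\operatorname{im}f_{\lambda,\mathfrak u}$.

**Lemma 4.1.**

(a) $g_\lambda^{-1}(\mathcal F_{\lambda+1})=\mathcal F_\lambda$ for every $\lambda$.

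(b) $g_\lambda$ is injective for $\lambda\gg0$.

(c) $f_\lambda$ is injective for $\lambda\ll0$.

*Proof.* By (3), $g_\lambda\mathcal F_\lambda\subset\mathcal F_{\lambda+1}$. Modulo the closed submodule $g_\lambda\mathcal F_\lambda+U\mathcal F_{\lambda+1}$, the same identity gives
$$f_{\lambda+1,\mathfrak u}x\equiv f_{\lambda+1,\mathfrak u-1}x\equiv f_{\lambda+1,\mathfrak u-2}x\equiv\cdots.$$
These elements tend to zero, so all of them lie in that submodule. Nakayama's lemma gives $g_\lambda\mathcal F_\lambda=\mathcal F_{\lambda+1}$. Since $\ker g_\lambda=\operatorname{im}f_\lambda\subset\mathcal F_\lambda$, part (a) follows.

A sequence of surjections $\mathcal F_\lambda\to\mathcal F_{\lambda+1}\to\cdots$ of Noetherian modules eventually consists of isomorphisms. This proves (b).

For (c), let $\lambda<0$ and put $\mathcal N_\lambda=\bigcap_{\mathfrak v}\ker v_{\lambda,\mathfrak v}$. Since $b^+(V_\lambda)=1$, the maps $v_{\lambda,\mathfrak v}$ take values in the finite group $H_{\rm red}(Y)$. By convergence, only finitely many are nonzero. So $\mathcal N_\lambda$ has finite codimension. By (3), $g_\lambda$ induces a map
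$$H(Y_\lambda)/\mathcal N_\lambda\to H(Y_{\lambda+1})/\mathcal N_{\lambda+1}.$$

This map is injective. Given $y\notin\mathcal N_\lambda$, take the largest $m$ such that all $v_{\lambda,\mathfrak v}y$ lie in $U^mH(Y)$. Choose $\mathfrak v$, minimal in its $\mathbb Z$-orbit, with $v_{\lambda,\mathfrak v}y\notin U^{m+1}H(Y)$. Then $\sum_jU^{j(j+1)/2}v_{\lambda,\mathfrak v+j}y$ is nonzero modulo $U^{m+1}$, so $g_\lambda y\notin\mathcal N_{\lambda+1}$.

The dimensions are finite, so these injections are bijections for $\lambda\ll0$. The map $v_{\lambda+1}$ kills both $\operatorname{im}g_\lambda$ and $\mathcal N_{\lambda+1}$, and is therefore zero. Exactness proves (c). ∎

**Lemma 4.2.** Let $\mathcal E\subset H^t(Y)$ be a homogeneous submodule, and let $y\notin\mathcal E$ be homogeneous. For every $\lambda\ll0$ there is a $\mathfrak u$ with
$$f_{\lambda,\mathfrak u}y\notin\sum_{\mathfrak u'}f_{\lambda,\mathfrak u'}\mathcal E.$$

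*Proof.* Let $P\subset H(Y,\mathfrak s)$ be the finite homogeneous piece containing $y$. Choose an extension $\mathfrak u$ of $\mathfrak s$ over $W_\lambda$ with $|\kappa(\mathfrak u)|\le1$.

We first show that $f_{\lambda,\mathfrak u}$ is injective on $P$ for $\lambda\ll0$. Fix $\lambda_0<0$ with $f_{\lambda_0}$ injective. For each nonzero $x\in P$, choose $\mathfrak u_x$ with $f_{\lambda_0,\mathfrak u_x}x\ne0$.

Put $q=\lambda_0-\lambda$. By (2), $W_{\lambda_0}\#q\overline{\mathbb{CP}}{}^2$ factors cleanly through $W_\lambda$, with $S_\lambda=S_{\lambda_0}+\sum E_i$. Once $q\geq|\kappa(\mathfrak u_x)|+1$, we can extend $\mathfrak u_x$ with $\langle c_1,E_i\rangle=\pm1$ so that the extension restricts to $\mathfrak u$. Then (P3) gives $f_{\lambda,\mathfrak u}x\ne0$.

The degree of $f_{\lambda,\mathfrak u'}$ is $\frac14(1-\kappa(\mathfrak u')^2/|\lambda|)$. For $\mathfrak u'=\mathfrak u$ this is nonnegative. Any other $\mathfrak u'$ with the same restriction to $Y_\lambda$ has $\kappa(\mathfrak u')=\kappa(\mathfrak u)+2j\lambda$ with $j\neq0$. The degrees of these other maps tend uniformly to $-\infty$ as $\lambda\to-\infty$.

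Since $H^t(Y)$ is bounded above, these other maps eventually contribute nothing in the degree of $f_{\lambda,\mathfrak u}y$. If the conclusion failed, we would therefore have $f_{\lambda,\mathfrak u}y=f_{\lambda,\mathfrak u}y'$ for some $y'\in\mathcal E\cap P$. This contradicts injectivity. ∎

## 5. Recovering the relative invariants

All modifications in this section are positive.

### One handle

Keep the notation of §4. Let $\Gamma_n$ consist of $n$ parallel $0$-framed meridians of $K$, and put
$$J_\lambda=\bigcap_n\pi\big(H^t(Y_\lambda^{\Gamma_n})\big)\subset H^t(Y_\lambda).$$
This is a decreasing intersection of homogeneous submodules. If $\lambda'>\max(\lambda,0)$, Lemma 3.1 shows that each $\mathrm{Spin}^c$ component of $G_{\lambda'-1}\circ\cdots\circ G_\lambda$ maps $J_\lambda$ into $J_{\lambda'}$.

**Lemma 5.1.** In Heegaard Floer homology, $J_\lambda=0$ for $\lambda\gg0$.

*Proof.* We first state the large surgery formula. Let $A$ and $\mathrm{gr}$ be the Alexander and Maslov gradings of generators $x$ of the knot Floer complex. For torsion $\mathfrak s$, let $C_s(K,\mathfrak s)\subset\mathbf{CF}^-(Y,\mathfrak s)$ be generated by the $U^ix$ with $i\ge0$ and $A(x)-i\le s$.

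For $\lambda>0$ and $\mathfrak v\in\mathrm{Spin}^c(V_\lambda)$ torsion on the boundary, put
$$s(\mathfrak v)=\tfrac12(\kappa(\mathfrak v)+\lambda),\qquad\deg_{\mathfrak v}y=\deg y+\deg v_{\lambda,\mathfrak v}.$$
By [OS3, Theorem 4.1] (see also [HL]), the following hold for every sufficiently large $s_0$, once $\lambda$ is large in terms of $K$ and $s_0$.

* **(LS1)** If $|s(\mathfrak v)|\le s_0$, then $H(Y_\lambda,\mathfrak v|_{Y_\lambda})\cong H_*(C_{s(\mathfrak v)}(K,\mathfrak v|_Y))$. This identifies $\deg_{\mathfrak v}$ with $\mathrm{gr}$, and $v_{\lambda,\mathfrak v}$ with the map induced by inclusion.
* **(LS2)** Every other torsion structure on $Y_\lambda$ has an extension $\mathfrak v$ for which $v_{\lambda,\mathfrak v}$ is an isomorphism.

*Step 1: a degree bound.* Let $K_n$ be the connected sum of $K$ with $n$ right-handed trefoils. Its knot complex is the tensor product of the complexes of the summands [OS3, §5]. The three generators for the trefoil have $(A,\mathrm{gr})=(1,0),(0,-1),(-1,-2)$.

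Let $\beta$ be the maximum of $\mathrm{gr}-A$ over the generators for $K$ in torsion structures. Generators for $K_n$ then satisfy $\mathrm{gr}-A\le\beta-n$. Hence $C_s(K_n,\mathfrak s)$ is supported in degrees at most $\beta+s-n$.

Surgery with coefficient $+1$ on two components of the Borromean rings turns the third into a right-handed trefoil. So changing each coefficient on $c_i$ from $0$ to $1$ turns $Y_\lambda^{\Gamma_n}$ into $Y_\lambda(K_n)$.

Apply the second line of (2) to the $c_i$. It shows that $D\#n\overline{\mathbb{CP}}{}^2$ factors cleanly through the cobordism
$$\tau:Y_\lambda(K_n)\to Y_\lambda(K)$$
that undoes the $+1$ surgeries on the $c_i$. Thus, on each torsion summand, $\pi$ factors through some $F_{\tau,\mathfrak w}$. Homologically, $\tau$ is a product blown up $n$ times, so this map has degree at most $0$.

Glue $\mathfrak w$ to a compatible $\mathfrak v$ on $V_\lambda(K)$. After reordering handles, $V_\lambda(K)\circ\tau$ begins with $V_\lambda(K_n)$. The classes $S_\lambda$ for $K$ and $K_n$ agree in this cobordism, because the rational Seifert chain can be chosen disjoint from all $c_i$ and $e_i$. The induced structure on $V_\lambda(K_n)$ therefore has the same value of $s$, and the same degree shift, as $\mathfrak v$.

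Now apply (LS1) to $K_n$. For any $n$ and $s_0$, and all sufficiently large $\lambda$, we obtain
$$\deg_{\mathfrak v}y\le\beta+s_0-n\tag{4}$$
whenever $|s(\mathfrak v)|\le s_0$ and $y\in J_\lambda\cap H(Y_\lambda,\mathfrak v|_{Y_\lambda})$ is nonzero and homogeneous.

*Step 2: for $\lambda>0$, every $v_{\lambda,\mathfrak v}$ kills $J_\lambda$.* Let $y\in J_\lambda$ be homogeneous. Extend $\mathfrak v$ over $V_\lambda\#q\overline{\mathbb{CP}}{}^2$ with all $\langle c_1,E_i\rangle=-1$. By (2) and (P3),
$$v_{\lambda,\mathfrak v}y=v_{\lambda+q,\mathfrak v'}y',\qquad y'\in J_{\lambda+q},\quad s(\mathfrak v')=s(\mathfrak v).$$
Fix $s_0\geq|s(\mathfrak v)|$. For each $n$, choose $q$ so large that (4) applies. If $v_{\lambda,\mathfrak v}y$ were nonzero, its degree would be at most $\beta+s_0-n$ for every $n$. So it is zero.

*Step 3: conclusion.* Fix $s_0$ as in (LS2). Only finitely many subcomplexes $C_s(K,\mathfrak s)$ have $|s|\le s_0$, and each has finite codimension in $\mathbf{CF}^-(Y,\mathfrak s)$. Hence the kernels of their inclusion maps on homology are supported in degrees at least some constant $-\beta'$.

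Choose $n>\beta+\beta'+s_0$, and then take $\lambda$ large. Suppose $y\in J_\lambda$ is nonzero and homogeneous. By Step 2 and (LS2), it lies in a summand covered by (LS1). By Step 2 again, $\deg_{\mathfrak v}y\ge-\beta'$. This contradicts (4). ∎

**Proposition 5.2.** In both theories, $J_\lambda\subset\mathcal F_\lambda$ for every $\lambda$.

*Proof.* By compactness, $J_\lambda=0$ if and only if for each $m$ there is an $n$ with
$$\pi H^t(Y_\lambda^{\Gamma_n})\subset U^mH^t(Y_\lambda).$$
By Lemmas 3.2 and 3.4, this inclusion is equivalent to
$$zH^t(Y_\lambda^{\Gamma_n})\subset U^mH^t(Y_\lambda^{\Gamma_n}).$$
The latter is a property of the module structure alone. So (KLT) transfers Lemma 5.1 to monopole Floer homology.

For arbitrary $\lambda$ and $y\in J_\lambda$, it follows that $g_{\lambda'-1}\cdots g_\lambda y\in J_{\lambda'}=0$ for large $\lambda'$. Repeated use of Lemma 4.1(a) gives $y\in\mathcal F_\lambda$. ∎

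### Several handles

**Proposition 5.3.** Let $W:Y\to Y_L$ be the trace of a framed link $L=K_1\cup\dots\cup K_\ell$. Suppose each $K_i$ is rationally null-homologous after surgery on $K_1,\dots,K_{i-1}$. Let $\Gamma_n$ consist of $n$ meridians of each component. Then
$$\bigcap_n\pi H^t(Y_L^{\Gamma_n})\subset\sum_{\mathfrak t}\operatorname{im}F_{W,\mathfrak t}.$$

*Proof.* Call the right side $\mathcal F_L$, and fix $m$. It suffices to find a collection $\Gamma$ of meridians with
$$\pi H^t(Y_L^\Gamma)\subset\mathcal F_L+U^mH(Y_L).$$
We use induction on $\ell$, the case $\ell=0$ being trivial. Choose such a collection $\Gamma'$ for $L'=L\setminus K_\ell$.

The knot $K_\ell$ is still rationally null-homologous in $Y_{L'}^{\Gamma'}$, since a rational Seifert chain can be made disjoint from the Bing doubles. By Proposition 5.2 and compactness, we can add enough meridians of $K_\ell$ to $\Gamma'$ to obtain a collection $\Gamma$ with the following property. The image of $H^t(Y_L^\Gamma)\to H^t(Y_L^{\Gamma'})$ lies in
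$$\sum_{\mathfrak u}f_{\mathfrak u}H^t(Y_{L'}^{\Gamma'})+U^mH^t(Y_L^{\Gamma'}),$$
where the $f_{\mathfrak u}$ are the maps of the last handle.

Apply the map $\pi$ for $\Gamma'$, and commute it past the $f_{\mathfrak u}$ using Lemma 3.1. The inductive hypothesis and the composition law give the required inclusion. ∎

### Two-handlebodies

A *2-handlebody* is a 4-manifold $Z$ built from handles of index at most $2$. Put $N=\partial Z$. Let $\mathcal F(Z)\subset H^t(N)$ be the $R$-span of all $a\psi_{Z,\mathfrak t}$ with $a\in\mathbb A(N)$ and $\mathfrak t|_N$ torsion.

**Theorem 5.4.** Let $Z$ be a 2-handlebody with $b^+(Z)>0$. Suppose $\operatorname{Tors}H_1(N)\to\operatorname{Tors}H_1(Z)$ is onto. Then there is a framed link $\Gamma\subset N$ such that, in both theories,
$$\pi\big(H^t_{\rm red}(N^\Gamma)\big)=\mathcal F(Z).$$

*Proof.* Write $Z=B\cup W$, where $B$ is a 1-handlebody and $W$ is the trace of a link $L\subset\partial B$. To apply Proposition 5.3, we first cancel some 1-handles.

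*An auxiliary enlargement.* After sliding 1-handles, we may assume that the first $p$ of them give a basis for the saturation of the span of $L$ in $H_1(B)$. Their classes are torsion in $H_1(Z)$.

Choose disjoint knots $u_1,\dots,u_p\subset\partial B\setminus L$ such that $u_i$ runs once over the $i$th 1-handle and over no other. The kernel of $H_1(N)\to H_1(Z)$ is generated by meridians of $L$. By the hypothesis, we can therefore band sum the $u_i$ with meridians so that each becomes torsion in $H_1(N)$.

Attach 2-handles successively along the $u_i$, with very negative framings. Each later knot stays rationally null-homologous. This gives a cobordism $Q:N\to\tilde N$ and a 2-handlebody $\tilde Z=Z\cup Q$. The decomposition is clean, so
$$\mathcal F(\tilde Z)=\sum_{\mathfrak q}F_{Q,\mathfrak q}\mathcal F(Z).$$
Since $H^t_{\rm red}(N)$ is finite, repeated use of Lemma 4.2 lets us choose the framings so that, in both theories:

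$(*)$ If $y\in H^t_{\rm red}(N)$ is homogeneous and all $F_{Q,\mathfrak q}y$ lie in $\mathcal F(\tilde Z)$, then $y\in\mathcal F(Z)$.

The new handles cancel the first $p$ 1-handles. Attaching them to $B$ thus gives a 1-handlebody $\tilde B$, in whose boundary every component of $L$ is null-homologous.

Split the linking form of $L\subset\partial\tilde B$ as a nondegenerate form plus a zero form. The nondegenerate part has an integral basis with all leading minors nonzero: take a basis adapted to the flag defined by a rational orthogonal basis. Put the basis of the zero part last. Realize this basis by sliding components of $L$ over one another, away from the $u_i$.

Now $L\subset\partial\tilde B$ satisfies the hypothesis of Proposition 5.3. Let $\Gamma_n$ consist of $n$ meridians of each component. That proposition and Lemma 3.3 give
$$\bigcap_n\pi H^t(\tilde N^{\Gamma_n})\subset\mathcal F(\tilde Z).\tag{5}$$

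*The inclusion $\subset$.* The homogeneous submodules $\pi H^t_{\rm red}(N^{\Gamma_n})$ decrease inside a finite module, so they stabilize. Let $y$ be a homogeneous element of the stable value. By Lemma 3.1 and (5), every $F_{Q,\mathfrak q}y$ lies in $\mathcal F(\tilde Z)$. By $(*)$, $y\in\mathcal F(Z)$. Take $\Gamma=\Gamma_n$, with $n$ large enough for both theories.

*The inclusion $\supset$.* In $\partial B$, the link $\Gamma$ is a $0$-framed unlink, so its Bing double is an unlink. Hence $(\partial B)^\Gamma$ is the connected sum of $\partial B$ with copies of $S^1\times S^2$, and $D$ cancels the corresponding 1-handles. So $\pi:H((\partial B)^\Gamma)\to H(\partial B)$ is onto.

Every generator of $\mathcal F(Z)$ therefore has the form
$$F_{W,\mathfrak t}\,\pi x=\pi\,F_{W^\Gamma,\mathfrak t^\Gamma}x.$$
A surface of positive square in $W$ gives one in $W^\Gamma$: replace its meridian discs in $\nu\Gamma\times I$ by surfaces missing the Bing doubles. Thus $b^+(W^\Gamma)>0$, and $F_{W^\Gamma,\mathfrak t^\Gamma}x$ lies in $H_{\rm red}$. ∎

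## 6. A cut that separates Spin$^c$ structures

**Lemma 6.1.** Let $X$ be closed with $b^+(X)\ge2$, and let $r\ge2$ annihilate $\operatorname{Tors}H_1(X)$. There is a decomposition $X=Z_1\cup_NZ_2$ into 2-handlebodies such that:

(a) $b^+(Z_i)>0$ for $i=1,2$, and $H_2(N)\to H_2(X)$ is zero;

(b) the kernel of $H^2(X)\to H^2(N)$ lies in $rH^2(X)$;

(c) $\operatorname{Tors}H_1(N)\to\operatorname{Tors}H_1(Z_i)$ is onto for $i=1,2$.

*Proof.* Choose $\alpha\in H_2(X)$ with $\alpha^2>0$, and a connected surface $\Sigma$ representing $r\alpha$.

Every class in $H_2(X;\mathbb Z/r)$ is carried by a map from a complex of the following kind: a connected oriented surface with one boundary component, attached to a circle by a map of degree $r$. To see this, represent the Bockstein of the class by a loop, bound $r$ times that loop, and correct by a closed surface. Such a complex has zero integral $H_2$.

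Let $P$ be the wedge of $\Sigma$ with such complexes for a generating set of $H_2(X;\mathbb Z/r)$. By PL general position, $P\to X$ may be taken to be an embedding except for finitely many double points. A regular neighbourhood of its image is a 2-handlebody.

Extend this to a handle decomposition of $X$ with no further 0-handles. Let $Z_1$ be the neighbourhood together with all further 1-handles. Its complement $Z_2$, turned upside down, is also a 2-handlebody. The manifold $Z_1$ is homotopy equivalent to a wedge of $P$ and circles. Thus $H_2(Z_1)=\mathbb Z[\Sigma]$, and $H_2(Z_1;\mathbb Z/r)\to H_2(X;\mathbb Z/r)$ is onto.

(a) The form of $Z_1$ is positive definite, so $H_2(N)\to H_2(Z_1)$ is zero. Under Poincaré duality, the image of $H_2(Z_2)$ in $H_2(X)$ is the kernel of $H^2(X)\to H^2(Z_1)$. Rationally this is $\alpha^\perp$. Hence $b^+(Z_2)=b^+(X)-1>0$.

(b) We have $H^2(-;\mathbb Z/r)=\operatorname{Hom}(H_2(-;\mathbb Z/r),\mathbb Z/r)$, so $H^2(X;\mathbb Z/r)\to H^2(Z_1;\mathbb Z/r)$ is injective. The image of $H_2(Z_2)$ therefore lies in $rH_2(X)$. So does the image of $H_2(Z_1)$. The sum of these images is Poincaré dual to the kernel in (b).

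(c) The same sum has finite index in $H_2(X)$. Hence the first map in the exact Mayer–Vietoris sequence
$$H_1(N)\to H_1(Z_1)\oplus H_1(Z_2)\to H_1(X)$$
has finite kernel.

The map $H_1(N)\to H_1(Z_1)$ is onto, and its kernel is finite because the form of $Z_1$ is nondegenerate. This proves (c) for $Z_1$.

Every torsion class in $H_1(X)$ is the Bockstein of a mod $r$ class, so it comes from a torsion class in $H_1(Z_1)$. Given a torsion class $x_2\in H_1(Z_2)$, choose a torsion class $x_1\in H_1(Z_1)$ with the same image in $X$. The pair $(x_1,x_2)$ comes from a class in $H_1(N)$. That class is torsion, since the first map above has finite kernel. ∎

## 7. Proofs of the main theorems

**Proof of Theorem 2.** Only finitely many $\mathfrak t'$ have a nonzero invariant in either theory. Also $\bigcap_n n!\,H^2(X)=0$. We can therefore choose $r\geq 2$, annihilating $\operatorname{Tors}H_1(X)$, such that no such $\mathfrak t'\ne\mathfrak t$ satisfies $\mathfrak t'-\mathfrak t\in rH^2(X)$.

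Take the decomposition of Lemma 6.1, with $N=\partial Z_1$. The structure $\mathfrak s=\mathfrak t|_N$ is torsion by (a). By (b), $\mathfrak t$ is the only extension of $\mathfrak s$ that can have a nonzero invariant. Since $H_1(N)\to H_1(X)$ is onto, we may lift $a$ to $\mathbb A(N)$.

Apply Theorem 5.4 to $Z_1$ and $Z_2$, obtaining links $\Gamma_1\subset N$ and $\Gamma_2\subset-N$. Make them disjoint by an isotopy. As links in $N$, give $\Gamma_1$ positive signs and $\Gamma_2$ negative signs. Put
$$\Gamma=\Gamma_1\cup\Gamma_2,\qquad M=N^\Gamma,\qquad\mathfrak r=\mathfrak s^\Gamma,\qquad w=\tilde az.$$
These choices are the same for both theories.

By Lemma 3.4, the action of $w$ is an automorphism followed by the composite
$$H(M)\xrightarrow{\pi'}H(N^{\Gamma_1})\xrightarrow{\pi_1}H(N)\xrightarrow{a}H(N)\xrightarrow{\iota_2}H(N^{\Gamma_2})\xrightarrow{\iota'}H(M).$$
Here all groups are taken in the structures corresponding to $\mathfrak s$. By Lemma 3.2, $\pi'$ is split surjective and $\iota'$ is split injective. The rank of $w$ on $H_{\rm red}(M,\mathfrak r)$ is therefore the rank of $\iota_2a\pi_1$ on reduced homology.

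By (P5), $\iota_2$ is adjoint to the map $\pi_2$ for the positive modification of $-N$ along $\Gamma_2$. So this rank equals the rank of the bilinear form
$$(x,y)\mapsto\langle a\pi_1x,\pi_2y\rangle$$
on the reduced groups. By Theorem 5.4, it is the rank of $(x,y)\mapsto\langle ax,y\rangle$ on the $\mathfrak s$-summands of $\mathcal F(Z_1)$ and $\mathcal F(Z_2)$.

These summands are spanned by the elements $a_i\psi_{Z_i,\mathfrak t_i}$, where $\mathfrak t_i$ extends $\mathfrak s$ and $a_i$ runs over a monomial basis of $\mathbb A(N)$. By (P5), the matrix of the form on these spanning sets has entries
$$\mathfrak m_{X,\mathfrak t_1\cup\mathfrak t_2}(a\,a_1a_2).$$
An entry vanishes unless $\mathfrak t_1\cup\mathfrak t_2=\mathfrak t$. Since $a$ has degree $d(\mathfrak t)$, it also vanishes unless $a_1=a_2=1$.

The only possible nonzero entry is thus $\mathfrak m_{X,\mathfrak t}(a)$. The rank is $1$ if this entry is nonzero, and $0$ otherwise. ∎

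**Proof of Theorem 1.** Both invariants vanish outside degree $d(\mathfrak t)$. In that degree, apply Theorem 2. The isomorphism (KLT) for $(M,\mathfrak r)$ preserves the $R$-torsion submodule and commutes with $w$. The two ranks are therefore equal. ∎
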